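\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\newcommand{\mc}{\mathcal}
\newcommand{\ov}{\overline}
\newcommand{\bb}{\mathbb}
\newcommand{\wt}{\widetilde}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ld}{\operatorname{ld}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\GL}{\operatorname{GL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{The Hassett--Keel program in every dimension}
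\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Hassett--Keel program, defined by $\Theta$-stability, for varieties of general type of any dimension. Let $\kappa$ be the CM line bundle and $\lambda$ the Hodge line bundle. For each component of the moduli of canonical models with $p_g>0$, we show that semistability for $\kappa-s\lambda$ is an open condition with finitely many walls, and that after an infinitesimal perturbation it has a projective good moduli space. Small $s$ gives the KSB compactification. For $s<2$, which corresponds to $\alpha>7/10$, all semistable varieties are canonically polarized, and this bound is sharp in every dimension. They need not be semi-log canonical: the simplest non-log canonical singularities appear exactly when $s$ reaches their local volume. The proofs combine the minimal model program for non-log canonical pairs with slope inequalities.
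\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\kappa$ and $\lambda$ be the CM and the Hodge line bundles on the stack $\ov{\mc M}_g$ of stable curves. Then
$$
K+\alpha\delta=(2-\alpha)(\kappa-s\lambda),\qquad\text{where } s=\frac{11-12\alpha}{2-\alpha},
$$
and the Hassett--Keel program describes how the moduli problem changes as $s$ grows. Cusps replace elliptic tails at $s=1$ ($\alpha=9/11$), and tacnodes replace elliptic bridges at $s=2$ ($\alpha=7/10$) \cite{HH1,HH2}; see \cite{AFSW,GMP} for the following steps. In these constructions the class of curves is prescribed by hand at each step. Following \cite{AFS,AHL}, Tasin and Viviani \cite{TV} define it instead by $\Theta$-stability \cite{HL}. They ask whether the semistable locus has a good moduli space polarized by $K+\alpha\delta$, and they prove this for $\alpha>9/11$, where it is $\ov{\mc M}_g$ itself.

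Both line bundles exist on the Koll\'ar--Shepherd-Barron (KSB) moduli space of stable varieties of any dimension \cite{Kol23}. There $\kappa$ is ample \cite{PX}, and so is $\kappa-s\lambda$ in a range of $s$ given by slope inequalities \cite{CTV}. There are signs of a program beyond this range. Laza and O'Grady \cite{LO} propose the surface singularities $E_{12},E_{13},E_{14}$ as the analogues of cusps and tacnodes, and their K3 tails do occur in the KSB boundary \cite{GPSZ,LSS}. The known wall-crossing theory for stable pairs \cite{ABIP} does not reach such singularities, since it varies a boundary divisor and all its objects are semi-log canonical (slc). This leads to the higher-dimensional form of the question in \cite{TV}.

\begin{question}\label{Q}
Does $\Theta$-stability for $\kappa-s\lambda$ define projective moduli spaces of varieties of general type beyond the KSB chamber? Which varieties do they parametrize?
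\end{question}

We use the following set-up. Let $\mc M$ be an irreducible component of the stack of complex projective $n$-folds with canonical singularities and ample canonical class, and let $\ov{\mc M}$ be its closure in the KSB stack, both with the reduced structure. Fix $m\ge1$ and put
$$
r:=h^0(X,mK_X),\qquad d:=(mK_X)^n\qquad\text{for } X\in\mc M.
$$
We assume that $r>0$. The main case is $m=1$; larger $m$ covers the components with $p_g=0$.

A \emph{quasi-canonical variety} is a reduced polarized $n$-fold $(X,L)$, with an $r$-dimensional vector space $V\to H^0(X,L)$ and a map $\theta:(\Omega_X^n)^{\otimes m}\to L$, such that \emph{near the base locus of $V$} the variety is slc and $\theta$ identifies $L$ with $mK_X$ (Definition \ref{D:qc}). Away from the base locus, any reduced singularity is allowed. Each $X\in\mc M$ is quasi-canonical with $V=H^0(mK_X)$, and we let $\mc U$ be the stack of quasi-canonical varieties that are limits of these. It carries the $\bb Q$-line bundles $\kappa=f_*(L^{n+1})$, $\lambda=\det V$ and $\lambda_k=\det f_*L^{[k]}$, where $k$ is a fixed sufficiently divisible integer. We write $\mc U(s)$ and $\mc U_\varepsilon(s)$ for the $\Theta$-semistable loci of $\kappa-s\lambda$ and $\kappa-s\lambda-\varepsilon\lambda_k$, and call the points of $\mc U(s)$ \emph{$s$-semistable}. The parameters $s\ge0$ and $\varepsilon>0$ are rational.

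\begin{theorem}\label{T:main}
The stack $\mc U$ is of finite type, and the following hold.
\begin{enumerate}
\item The locus $\mc U(s)$ is open. As a function of $s$, it is locally constant outside a finite set of rational walls.
\item There is $\varepsilon_0>0$ such that, for all $s$ and all $\varepsilon\le\varepsilon_0$, the locus $\mc U_\varepsilon(s)$ is open and has the projective good moduli space
$$
\Proj\bigoplus_{j}H^0\big(\mc U,\,j(\kappa-s\lambda-\varepsilon\lambda_k)\big).
$$
As $s$ varies, these spaces undergo finitely many wall-crossings by variation of GIT.
\item For fixed $s$ and $\varepsilon\ll1$, the stack $\ov{\mc M}(s):=\mc U_\varepsilon(s)$ does not depend on $\varepsilon$. It contains all $s$-stable points and is contained in $\mc U(s)$.
\item For $0<s<d/r$, the good moduli space of $\ov{\mc M}(s)$ is a compactification of the coarse space of $\mc M$. For $0<s\ll1$ we have $\ov{\mc M}(s)=\mc U(s)=\ov{\mc M}$.
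\end{enumerate}
\end{theorem}

Thus the term $\varepsilon\lambda_k$ only breaks ties among strictly semistable points, as Gieseker stability does for slope semistable sheaves. On Gorenstein curves with $m=1$ we have $\lambda_k=\binom k2\kappa+\lambda$, so that it amounts to a small change of $\alpha$.

The map $\theta$ may vanish on some components of $X$. If it vanishes on none, we say that $X$ is \emph{canonically polarized}. In this case every one-parameter smoothing $\mc X$ of $X$ in $\mc U$ is $\bb Q$-Gorenstein with $L=mK_{\mc X}$, and for $m=1$ we have $L\cong\omega_X$ outside codimension two (Lemma \ref{L:smoothing}). Stability forces this property in a range that depends neither on $n$ nor on $\mc M$.

\begin{theorem}\label{T:can}
Assume that $m=1$ and $s<2$, that is $\alpha>7/10$, or that $m$ is arbitrary and $s<1$. Then every $s$-semistable variety is canonically polarized. For $m=1$ the bound $s<2$ is sharp in every dimension.
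\end{theorem}

For curves, no wall occurs before $s=1$ \cite{TV}. The next result shows that this is special to dimension one. We denote by $\vol(X,x)$ the local volume of a singularity \cite{Wahl,BdFF}; see \S\ref{Sub:points}.

\begin{theorem}[see Theorem \ref{T:point}]\label{T:wall}
Let $m=1$, and let $X\in\mc U$ be normal and canonically polarized, with $V=H^0(K_X)$ very ample. Assume that $X$ has exactly one non-log canonical point $x$, and that the canonical forms vanishing at $x$ have logarithmic poles on a log resolution. Then $X$ is not $s$-semistable for $s<\vol(X,x)$, and it is $s$-stable for
$$
\vol(X,x)<s<\frac{K_X^n-\vol(X,x)}{p_g(X)}.
$$
\end{theorem}

For instance, surfaces of degree at least five in $\bb P^3$ with one point of type $E_{12}$, $E_{13}$ or $E_{14}$ enter the moduli space exactly at $s=1/42$, $1/20$ and $1/12$. Similar examples exist in every dimension $n\ge 2$ (Example \ref{E:walls}).

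The proof of Theorem \ref{T:main} rests on the stack $\mc B$ of quasi-canonical varieties with a basis of $V$, so that $\mc U=[\mc B/\GL_r]$.

\begin{theorem}[Theorem \ref{T:proper} + Theorem \ref{T:ample}]\label{T:B}
The stack $\mc B$ is proper and Deligne--Mumford. On its coarse space, $\kappa$ is nef and $\kappa-\varepsilon\lambda_k$ is ample for $0<\varepsilon\le\varepsilon_0$.
\end{theorem}

The points of $\mc B$ where $V\to H^0(L)$ is zero are KSB-stable varieties, and those where $\theta=0$ are branchvarieties in the sense of Alexeev--Knutson \cite{AK10}. To construct limits in $\mc B$, we take the ample model of the \emph{maximum} of two divisors: the relative $m$-canonical divisor and the moving part of $V$. This maximum is not log canonical, but on a suitable toroidal model it is free along the non-log canonical locus, so that a theorem of Hashizume \cite{Has} applies. As in Karu \cite{Kar}, working over a higher-dimensional base gives boundedness at the same time.

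For ampleness, we bound the slopes of the bundles $f_*L^{[jk]}$ from both sides and then argue in the spirit of Cornalba--Harris \cite{CH} and Koll\'ar \cite{Kol90}. The negative sign of $\lambda_k$ has a precedent in Deopurkar's work on covers of curves \cite{Deo}. For equidimensional branchvarieties, projectivity and its application to GIT for linear series are due to \cite{HFJR}. Finally, Theorem \ref{T:can} comes from a Cayley--Bacharach argument, and Theorem \ref{T:wall} from a variant of Xiao's method \cite{Xiao}.

\begin{remark}
We point out three limits of these results. Stability is tested on all test configurations in $\mc U$, including those whose central fibre is not canonically polarized. The perturbation is needed in our construction, because $\kappa$ is not always ample on $\mc B$ (Example \ref{E:double}). Lastly, the sections in Theorem \ref{T:main}(2) are taken on $\mc U$; we do not claim that every section on $\ov{\mc M}$ extends to $\mc U$.
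\end{remark}

\section{Preliminaries}

We work over $\bb C$ and follow \cite{Kol23}. A flat morphism $f:X\to S$ to a reduced scheme is \emph{locally stable} if its fibres are slc and $K_{X/S}$ is $\bb Q$-Cartier. The sheaves $\omega^{[j]}_{X/S}$ are then flat and commute with base change. For a family of KSB-stable varieties and $j\ge1$, the same holds for $f_*\omega_{X/S}^{[j]}$. We will use the following criterion \cite[Thm. 4.54, Cor. 4.55]{Kol23}:
\begin{equation}\label{E:crit}
\text{for $S$ smooth, $f$ is locally stable}\iff (X,f^*D)\text{ is slc for every snc divisor }D\subset S.
\end{equation}

\subsection{Quasi-canonical varieties}

\begin{definition}\label{D:qc}
Let $S$ be a reduced scheme. Consider a flat projective morphism $f:X\to S$ with reduced fibres of pure dimension $n$, a coherent sheaf $L$ on $X$ flat over $S$, a vector bundle $V$ of rank $r$ on $S$, and maps
$$
v:f^*V\to L,\qquad \theta:(\Omega^n_{X/S})^{\otimes m}\to L.
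$$
The \emph{base locus} $\Bs\subset X$ is the complement of the largest open set on which $L$ is invertible and $v$ is surjective. These data form a \emph{quasi-canonical family} if the following conditions hold.
\begin{itemize}
\item[(Q1)] On a neighbourhood of $\Bs$, the morphism $f$ is locally stable and $\theta$ induces an isomorphism $\omega_{X/S}^{[m]}\cong L$.
\item[(Q2)] For sufficiently divisible $j$, the line bundle $L^{[j]}$, obtained by gluing $\omega_{X/S}^{[mj]}$ near $\Bs$ to $L^{\otimes j}$ on $X\setminus\Bs$, is $f$-ample.
\end{itemize}
A \emph{quasi-canonical variety} is a quasi-canonical family over a point. We denote it simply by $X$.
\end{definition}

We will often use that a flat family with reduced fibres, normal base and normal generic fibre has normal total space, by Serre's criterion.

\subsection{Stacks of varieties}

Fix a multiple $k_0$ of the Cartier indices of the varieties in $\ov{\mc M}$. Consider tuples $(f,L,V,v,\theta)$ as above, over any base and without conditions on the fibres or (Q1), (Q2), together with an $f$-ample line bundle $A$ and a map $L^{\otimes k_0}\to A$. They form a quasi-separated algebraic stack, locally of finite type, because polarized schemes, flat sheaves and homomorphisms to flat sheaves do. Let $\mc Z$ be the reduced closure of the image of $\mc M$ in this stack. Let $\mc U\subset\mc Z$ be the set of points which are quasi-canonical varieties and for which the last map induces $L^{[k_0]}\cong A$.

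\begin{lemma}\label{L:stack}
The set $\mc U$ is open in $\mc Z$, and the universal family over it is quasi-canonical. The map $\ov{\mc M}\to\mc U$ is an open immersion. Its image is the locus where $X$ is slc, $\theta$ induces $\omega_X^{[m]}\cong L$, and $V\to H^0(X,L)$ is injective.
\end{lemma}

\begin{proof}
Let $S\to\mc Z$ be smooth, let $0\in S$ map to $\mc U$, and let $x\in X_0$. The fibres near $X_0$ are reduced of pure dimension $n$. If $x\notin\Bs$, then by flatness and Nakayama's lemma $L$ is invertible, $v$ is surjective and $L^{\otimes k_0}\cong A$ near $x$.

Suppose instead that, near $x$, the fibre $X_0$ is slc and $\theta$ induces $\omega_{X_0}^{[m]}\cong L_0$. Choose a neighbourhood $U\subset X$ of $x$ on which $\mc O_X$ and $L$ have $S_2$ fibres. After shrinking $U$, there is an open set $U^\circ\subset U$, with complement of codimension at least two in each fibre, on which the fibres are at worst nodal, $L$ is invertible and $L^{\otimes k_0}\cong A$.

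On the smooth locus of $f$, the map $\theta$ is a section of $L\otimes\omega_{X/S}^{-m}$. It is regular on the generic fibres of $U^\circ\to S$, since these are normal. Its polar part is locally a section of an $S$-flat sheaf and $S$ is reduced, so $\theta$ is regular on $U^\circ$. Its zero locus is locally principal and misses $U_0^\circ$. The closure of this locus has all nonempty fibres of dimension at least $n-1$, so it misses $U_0$. Shrinking $U$ and pushing forward from $U^\circ$, we obtain $L\cong\omega_{U/S}^{[m]}$ and $A\cong\omega_{U/S}^{[mk_0]}$. By inversion of adjunction, $f$ is locally stable near $x$.

Since $f$ is proper, this proves the first assertion. If the second case applies to every $x\in X_0$, the family is KSB-stable near $0$. Then $f_*L$ is locally free of rank $r$ and commutes with base change, which gives the other assertions.
\end{proof}

\begin{lemma}\label{L:smoothing}
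Let $X\in\mc U$ have irreducible components $X_i$. There is a family $\mc X\to(C,0)$ in $\mc U$ over a smooth curve, with $\mc X_0=X$ and all other fibres in $\mc M$. For any such family, $\mc X$ is normal and $\theta$ identifies $L$ with $\mc O_{\mc X}(mK_{\mc X/C}+\sum a_iX_i)$. Here $a_i\ge0$, and $a_i>0$ if and only if $\theta|_{X_i}=0$. If $m=1$ and all $a_i=0$, then $L|_X\cong\omega_X$ outside codimension two.
\end{lemma}

\begin{proof}
The family exists because $\mc M$ is dense in $\mc U$. The sheaf $L$ is reflexive on the normal variety $\mc X$, and $f$ is smooth at the generic point of $X_i$. We let $a_i$ be the order of vanishing of $\theta$ there. The last assertion is adjunction, as $\mc X$ is Cohen--Macaulay in codimension two.
\end{proof}

Let $\mc B\to\mc U$ be the frame bundle of $V$. We put $\lambda:=\det V$, and $\lambda_j:=\det Rf_*L^{[j]}$ for $j$ divisible by $k_0$. We define the $\bb Q$-line bundle $\kappa$ by the Knudsen--Mumford expansion
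$$
\lambda_j=\frac{j^{n+1}}{(n+1)!}\,\kappa+O(j^n).
$$
On a family over a complete curve, $\deg\kappa=L^{n+1}$. On $\ov{\mc M}$, the class $\kappa$ is $m^{n+1}$ times the CM line bundle.

\subsection{$\Theta$-stability and filtrations}\label{Sub:theta}

A \emph{test configuration} for $X\in\mc U$ is a map $\Theta=[\bb A^1/\bb G_m]\to\mc U$ sending $1$ to $X$. We extend it trivially over $\infty$ to a family over $\bb P^1$. The \emph{weight} of a line bundle on $\mc U$ is its degree on this $\bb P^1$, which agrees with the sign convention of \cite{TV}. The point $X$ is \emph{$\Theta$-semistable} for the line bundle if all weights are non-negative, and \emph{stable} if they are positive on all non-trivial test configurations.

Let $t$ be the coordinate on $\bb A^1$, and put $R_j:=H^0(X,L^{[j]})$ for sufficiently divisible $j$. A test configuration gives a filtration $w$ of $V$ and a multiplicative filtration $\wt w$ of $\bigoplus R_j$: the weight of $\sigma$ is the largest $i$ such that $t^{-i}\sigma$ extends over $t=0$. The weight of $\lambda$ is the sum of the weights of $V$, counted with multiplicity, and likewise for $\lambda_j$ and $R_j$. Hence the weight of $\kappa$ is
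\begin{equation}\label{E:kappa}
\lim_{j\to\infty}\frac{(n+1)!}{j^{n+1}}\left(\int_0^\infty\dim R_j^{\ge y}\,dy-\int_{-\infty}^0\dim\big(R_j/R_j^{\ge y}\big)\,dy\right),
\end{equation}
where $R_j^{\ge y}=\{\sigma:\wt w(\sigma)\ge y\}$.

\section{Limits via the minimal model program}

In this section we prove the first half of Theorem \ref{T:B}.

\begin{theorem}\label{T:proper}
If $k_0$ is sufficiently divisible, then $\mc B$ is a proper Deligne--Mumford stack, and its set of points does not depend on $k_0$.
\end{theorem}

\subsection{Uniqueness}

Let $\mc X$ be a family in $\mc U$ over a discrete valuation ring $R$. Let $F$ be a prime divisor in the special fibre of a normal birational model $W$ of an irreducible component of $\mc X$. Let $\xi$ be a relative $n$-form that generates $\omega_{W/R}(F-W_0)$ at the generic point of $F$. In the stalk of $L$ at the generic point of that component, we define the lattice
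$$
\Lambda_F:=\mc O_{W,F}\cdot v(V)+\mc O_{W,F}\cdot\theta(\xi^{\otimes m}).
$$
It depends only on $\ord_F$, the generic fibre and the $R$-module $V$. Its second summand is the lattice that defines the weight function of \cite{MN}.

\begin{lemma}\label{L:lattice}
Every section of $L^{[j]}$ on $\mc X$ lies in $\Lambda_F^{\otimes j}$. If $F$ is a component of $\mc X_0$, then $\Lambda_F$ is the stalk of $L$ at the generic point of $F$. In particular, if the generic fibre is normal, a section of $L^{[j]}$ on it extends to $\mc X$ if and only if it lies in $\Lambda_F^{\otimes j}$ for all $F$.
\end{lemma}

\begin{proof}
If the centre of $F$ on $\mc X$ is not contained in $\Bs$, then $v$ generates $L$ at its generic point. Otherwise $(\mc X,\mc X_0)$ is slc there and $L^{[j]}=\omega_{\mc X/R}^{[mj]}$, so local sections of $L^{[j]}$ lie in $\mc O_{W,F}\cdot\xi^{\otimes mj}$. This proves the first assertion. At the generic point of a component of $\mc X_0$ the family is smooth, both $v$ and $\theta$ are regular, and at least one of them is surjective by (Q1). This proves the second assertion, and the third follows from the normality of $\mc X$.
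\end{proof}

\subsection{Existence}

We need the following three results.

\begin{itemize}
\item[(A)] \cite[Thm. 2.1, Props. 4.4 and 5.1]{AK00}. A surjective morphism of projective varieties with geometrically integral generic fibre has a toroidal birational model whose boundary contains the preimage of a given proper closed subset. After projective subdivisions and a normalized base change by a Kawamata cover, a toroidal morphism to a smooth base becomes equidimensional with reduced fibres, the base being again smooth.
\item[(B)] \cite[Cor. 1.4]{Has}. Let $Y\to T$ be a projective morphism of normal quasi-projective varieties with $Y$ $\bb Q$-factorial. Let $\Delta\ge0$ and let $H$ be relatively ample. Assume that $K_Y+\Delta+H$ is relatively pseudo-effective, and that its relative stable base locus misses the non-lc locus of $(Y,\Delta)$. Then some $(K_Y+\Delta+H)$-MMP over $T$ ends with a $\bb Q$-factorial model on which this divisor is relatively semiample.
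\item[(C)] \cite[Thm. 0.4]{AK10}. The stack of finite maps from reduced schemes to a fixed projective scheme, with fixed Hilbert polynomial and fixed degree in each dimension, is proper with finite diagonal.
\end{itemize}

\begin{proposition}\label{P:exist}
There is a quasi-canonical family with $V=\mc O^r$ over a normal projective variety $T$, such that a dense open subset of $T$ maps dominantly to $\mc B\times_{\mc U}\mc M$.
\end{proposition}

\begin{proof}
Start from any projective variety $T$ with a dense open subset that maps dominantly to $\mc B\times_{\mc U}\mc M$. We are free to replace $T$ by an alteration.

\emph{Step 1: a toroidal model.} Choose a projective birational model $f:Y\to T$ of the family, whose generic fibre dominates the given one, and on which the basis of $V$ defines a morphism to $\bb P^{r-1}$. Let $M$ be the pull-back of $\mc O(1)$. It is generated by sections $v_1,\dots,v_r$, which identify $M$ with $mK_{Y/T}$ on a dense open set where $f$ is smooth.

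By (A) we may assume that $f:(Y,D_Y)\to(T,D_T)$ is toroidal and that this open set contains $Y\setminus D_Y$. Put $K^{\log}:=K_Y+D_Y-f^*(K_T+D_T)$. Then $mK^{\log}=M+Z$ for a Cartier divisor $Z$ supported on $D_Y$. We subdivide each cone along the hyperplane on which the linear function of $Z$ vanishes. This gives
$$
mK^{\log}=M+Z_+-Z_-,
$$
where $Z_+$ and $Z_-$ are effective Cartier divisors with disjoint supports. This relation is preserved by the remaining operations in (A), since $K^{\log}$ is compatible with them. So we may assume that $T$ is smooth and that $f$ is equidimensional with reduced fibres. After a small toroidal modification, $Y$ is $\bb Q$-factorial and klt, and $f$ is locally stable by \cite[Thm. 4.54]{Kol23}.

Now $K^{\log}=K_{Y/T}+D^h$, where $D^h$ is the horizontal part of $D_Y$. The varieties of $\mc M$ have canonical singularities, so the $v_i$ are regular $m$-canonical forms on the generic fibre of $f$. Hence the horizontal coefficients of $Z_+-Z_--mD^h$ are non-negative. It follows that $G:=Z_-$ is vertical and that $G':=Z_+-mD^h$ is effective. We define
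\begin{equation}\label{E:max}
L_Y:=M+G'=mK_{Y/T}+G,\qquad\text{where }\Supp G\cap\Supp G'=\emptyset.
\end{equation}
We regard the $v_i$ as sections of $L_Y$. Their common zero locus is $\Supp G'$.

\emph{Step 2: the minimal model.} The divisor $L_Y$ is big over $T$. Write $L_Y\sim_{\bb Q,T}H+E$ with $H$ relatively ample and $E\ge0$. For small $\delta>0$, the non-lc locus of $(Y,G/m+\delta E)$ lies in $\Supp G$, because $Y$ is klt. Moreover
$$
K_Y+G/m+\delta E+\delta H\sim_{\bb Q,T}(1/m+\delta)L_Y.
$$
By \eqref{E:max} and (B), there is an $L_Y$-MMP $Y\dashrightarrow Y'$ over $T$ such that $L_{Y'}$ is relatively semiample. Each step contracts only curves on which all the $v_i$ vanish, so it is an isomorphism near $G$. For every snc divisor $D\subset T$, the steps are also $(K_Y+G/m+f^*D)$-negative, so they do not decrease discrepancies. By \eqref{E:crit}, $Y'\to T$ is locally stable. In particular, its fibres are reduced of pure dimension $n$.

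\emph{Step 3: the ample model.} Let $\psi:Y'\to X$ be the birational contraction defined by $L_{Y'}$ over $T$, and put $L:=\psi_*L_{Y'}$. Then $L$ is $\bb Q$-Cartier and relatively ample, and $L_{Y'}=\psi^*L$. The general fibres of $X\to T$ are the original canonical models.

At each point of $G$ some $v_i$ does not vanish. The divisor of $v_i$ on $X$ pulls back to its divisor on $Y'$, so it misses the image of that point. Thus $L$ is invertible and generated by the $v_i$ near $\psi(G)$. Over $X\setminus\psi(G)$ we have $L=mK_{X/T}$ and $\psi$ is crepant, so $X\setminus\psi(G)\to T$ is locally stable by \eqref{E:crit}.

The fibres of $X\to T$ have pure dimension $n$. By a dimension count, $\psi$ is finite over their generic points, and so it is an isomorphism there by Zariski's main theorem. Hence the smooth locus of $X\to T$ is dense in every fibre. On this locus, the equality $L=mK_{X/T}+\psi_*G$ defines $\theta$.

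\emph{Step 4: flatness.} The general fibres of $X\to T$ are reduced subschemes of $X$. By (C), there are a normal alteration $T'\to T$, a flat family $X'\to T'$ with reduced fibres, and a finite map $X'\to X\times_TT'$ which is an isomorphism over a dense open subset of $T'$. The variety $X'$ is normal. The scheme $X\times_TT'$ is normal wherever it is smooth or locally stable over $T'$, so the finite map is an isomorphism there.

The pull-back $L'$ of $L$ is therefore invertible and generated by the $v_i$ near the preimage of $\psi(G)$, and it equals $\omega^{[m]}_{X'/T'}$ elsewhere. It is flat, reflexive and relatively ample. The map $\theta$ is defined outside codimension two in $X'$, so it extends to $X'$. This is the required family.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:proper}]
By \cite[Tag 0E95]{Stacks}, separatedness can be checked on discrete valuation rings whose generic point maps to the dense substack lying over $\mc M$. For such a family, Lemma \ref{L:lattice} shows that the framed generic fibre determines the ring $\bigoplus H^0(\mc X,L^{[j]})$, and hence $\mc X$. It also determines the reflexive sheaf $L$, since it determines its stalks in codimension one. So $\mc B$ is separated. Its stabilizers are proper and affine, hence finite.

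If $k_0$ is sufficiently divisible, Proposition \ref{P:exist} gives a dominant morphism $T\to\mc B$ from a projective variety. It is surjective because $\mc B$ is separated. Hence $\mc B$ is proper, and its points are the fibres of the family over $T$.
\end{proof}

\section{Projectivity via slope inequalities}

By Theorem \ref{T:proper}, $\mc U$ is of finite type. We fix a multiple $k$ of $k_0$ such that, for every $X\in\mc U$, the line bundle $A:=L^{[k]}$ is very ample, its positive powers have no higher cohomology, the maps $\Sym^jR_k\to R_{jk}$ are surjective, and $X$ is cut out by quadrics. We put
$$
E_j:=f_*A^{\otimes j},\qquad p:=\operatorname{rk}E_1,\qquad \eta:=(p+1)k^{n+1}\kappa-\lambda_k.
$$

\subsection{Slope inequalities}

We use Fujino's weak positivity theorem \cite[Thm. 1.1]{Fuj} in the following form. If $(Y,\Delta)$ is a projective lc pair, $g:Y\to C$ is a surjection to a smooth curve and $l(K_Y+\Delta)$ is Cartier, then $g_*\mc O_Y(l(K_{Y/C}+\Delta))$ is nef. The bootstrapping argument below goes back to Viehweg and Koll\'ar; see \cite{Kol90}.

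\begin{proposition}\label{P:nef}
For every family $\mc X\to C$ in $\mc B$ over a smooth projective curve, $L$ is nef. In particular, $\kappa$ is nef on $\mc B$.
\end{proposition}

\begin{proof}
Let $Z$ be the normalization of an irreducible component of $\mc X$. Let $H$ be the pull-back of $L/m$ to $Z$, and let $\Phi$ be the class of a fibre. Since $V$ is trivial, $H$ has non-negative degree on every curve that does not map into $\Bs$. So we may assume that $Z$ meets the preimage of $\Bs$. Let $U\subset Z$ be the preimage of the neighbourhood in (Q1).

On a suitable resolution $\pi:Y\to Z$, the map $\theta$ gives $\pi^*H=K_{Y/C}+\Delta$, where $\Delta$ has snc support. Over $U$, this is the crepant pull-back of the lc pair formed by $U$ and its conductor. So we can write $\Delta=\Delta_0+P$, where $\Delta_0$ has coefficients in $[0,1]$, the divisor $P$ is integral, and $-P$ is effective and exceptional over $U$. Choose $q\ge2$ such that $qH$ is Cartier and $\pi_*\mc O_Y(-P)\otimes\mc O_Z(qH)$ is relatively generated over $C$.

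Let $a_0\ge0$ be minimal such that $H+a_0\Phi$ is nef, and let $a>a_0$ be rational. Then $H+a\Phi$ is ample, so
$$
D:=\pi^*\big(qH+(q-1)a\Phi\big)-P=K_{Y/C}+\Delta_0+(q-1)\pi^*(H+a\Phi)
$$
is $\bb Q$-linearly equivalent to $K_{Y/C}+\Delta'$ for an lc pair $(Y,\Delta')$. For divisible $l$, the direct image of $\mc O_Y(lD)$ on $C$ is therefore nef. By the choice of $q$, it generates $\mc O_Z(l(qH+(q-1)a\Phi))$ on $U$. So $H+\frac{q-1}qa\Phi$ has non-negative degree on all complete curves in $U$, and hence on all curves in $Z$. Letting $a$ tend to $a_0$, we get $a_0\le\frac{q-1}qa_0$. Thus $a_0=0$.
\end{proof}

\begin{proposition}\label{P:slopes}
The line bundle $\eta$ and the vector bundles $E_j\otimes\eta^{\otimes j}$ and $E_j^\vee\otimes\eta^{\otimes j}$, for $j\ge1$, are nef on $\mc B$.
\end{proposition}

\begin{proof}
Take a family $\mc X\to C$ over a smooth projective curve, and put $b:=A^{n+1}\ge0$ and $h:=\deg\eta=(p+1)b-\deg E_1$.

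Let $E'\subset E_j$ be a semistable subbundle of slope $\mu>0$. The map $f^*E'\to A^{\otimes j}$ is nonzero on some irreducible component $\mc X'$ of $\mc X$. The $\bb Q$-twist of $E'$ by $-\mu$ is nef, so $jA-\mu\Phi$ is pseudo-effective on $\mc X'$. Since $A$ is nef, we obtain
$$
\mu\le\mu\,(A^n\cdot\Phi\cdot\mc X')\le j\,(A^{n+1}\cdot\mc X')\le jb.
$$
Thus $\mu_{\max}(E_j)\le jb$. For $j=1$ this gives $h\ge b\ge0$. It also shows that every quotient of $E_1$ has degree at least $\deg E_1-pb\ge-h$, so that $\mu_{\min}(E_1)\ge-h$. As $E_j$ is a quotient of $\Sym^jE_1$, we conclude that
$$
-jh\le\mu_{\min}(E_j)\le\mu_{\max}(E_j)\le jh,
$$
which is the assertion.
\end{proof}

\subsection{Ampleness}

Since $A$ is very ample, the Jacobian map
$$
\textstyle\bigwedge^{n+1}R_k\otimes\mc O_X\to\Omega^n_X\otimes A^{\otimes(n+1)},\qquad \sigma_0\wedge\dots\wedge\sigma_n\mapsto\sigma_0^{n+1}\,d(\sigma_1/\sigma_0)\wedge\dots\wedge d(\sigma_n/\sigma_0),
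$$
is surjective. Put $q:=(n+1)mk+1$. Multiplication, the $k$-th power of $v$, and the $k$-th power of $\theta$ composed with the Jacobian give maps of vector bundles on $\mc B$:
\begin{equation}\label{E:tensors}
\Sym^2E_1\to E_2,\qquad \Sym^k\mc O^r\to E_1,\qquad \big(\textstyle\bigwedge^{n+1}E_1\big)^{\otimes mk}\to E_q.
\end{equation}

\begin{lemma}\label{L:finite}
The fibres of the maps \eqref{E:tensors} at a point of $\mc B$, up to isomorphisms of the fibres of $E_1,E_2,E_q$, determine that point up to finitely many choices.
\end{lemma}

\begin{proof}
The first map determines $(X,A)$. The second determines the sections $v_i^k$ of $A$, and so their common zero locus, which is $\Bs$. The third determines $\theta^k$.

At a generic point of $X$, choose a nonzero $n$-form $\xi$. The stalk of $L$ is spanned by $v_1,\dots,v_r,\theta(\xi^{\otimes m})$, and we know the $k$-th powers of these elements. So there are finitely many possibilities for their ratios. Once these are chosen, the torsion-free sheaf $L$ is determined inside the sum of its generic stalks: it is the image of $v$ outside $\Bs$, and the image of $\omega_X^{[m]}$ near $\Bs$.
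\end{proof}

\begin{theorem}\label{T:ample}
The class $\eta$ is ample on the coarse space $B$ of $\mc B$. Hence $\kappa-\varepsilon\lambda_k$ is ample for $0<\varepsilon\le\varepsilon_0:=1/((p+1)k^{n+1})$.
\end{theorem}

\begin{proof}
We know that $\eta$ is nef. By the Nakai--Moishezon criterion for algebraic spaces \cite[Thm. 3.11]{Kol90}, it suffices to show that $\eta$ is big on every smooth projective variety $T\to\mc B$ that is generically finite over its image in $B$.

Let $P\to T$ be the bundle of bases of $E_1$, $E_2$ and $E_q$. It is a torsor under a product $\mathsf G$ of general linear groups. The matrices of the maps \eqref{E:tensors} define an equivariant morphism from $P$ to a representation of $\mathsf G$. Let $W$ be the closure of its image. By Rosenlicht's theorem, there are invariant rational functions $\varphi_1,\dots,\varphi_l$ on $W$ that separate general orbits. They define a rational map
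$$
\varphi=(1:\varphi_1:\dots:\varphi_l):T\dashrightarrow\bb P^l,
$$
which is generically finite onto its image by Lemma \ref{L:finite}. After blowing up $T$, we may assume that $\varphi$ is a morphism.

The functions $a\in\bb C[W]$ with $a\varphi_i\in\bb C[W]$ for all $i$ form a nonzero $\mathsf G$-stable ideal. Choose a nonzero finite-dimensional subrepresentation $Q$ of it, and let $\mc Q$ be the associated vector bundle on $T$. The rule $a\mapsto(a,a\varphi_1,\dots,a\varphi_l)$ gives a nonzero map
$$
\mc Q\to\varphi^*\mc O(-1)\subset\mc O_T^{l+1}.
$$
The bundle $\mc Q$ is a direct summand of a sum of tensor products of the $E_j$ and their duals. By Proposition \ref{P:slopes}, $\mc Q\otimes\eta^{\otimes c}$ is nef for some $c>0$. So $c\eta-\varphi^*\mc O(1)$ is pseudo-effective, and $\eta$ is big. The last assertion follows because $\kappa$ is nef.
\end{proof}

\subsection{Moduli spaces and walls}

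The group $\GL_r$ acts on the projective variety $B$, and $\kappa,\lambda,\lambda_k$ descend to linearized $\bb Q$-line bundles. Equivariant vector bundles on $\bb A^1$ split. So, after a choice of basis, a test configuration consists of a one-parameter subgroup $\rho$ of $\GL_r$ and an extension to $\bb A^1$ of the orbit map $\bb G_m\to\mc B$. By Theorem \ref{T:proper} this extension is unique, and it exists once $\rho$ is replaced by a positive multiple.

This has two consequences. First, the weights of \S\ref{Sub:theta} are the Hilbert--Mumford weights on $B$. Second, every filtration $w$ of $V$ has a positive multiple that comes from a unique test configuration. Rescaling its weights, we obtain numbers $\kappa(w)$ and $\lambda(w)$, and
\begin{equation}\label{E:HM}
X\text{ is $s$-semistable}\iff\kappa(w)\ge s\lambda(w)\text{ for every filtration $w$ of $V$}.
\end{equation}
Similarly, $X$ is $s$-stable if and only if the inequality is strict for all $w\ne0$.

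\begin{proof}[Proof of Theorem \ref{T:main}(1)--(3)]
We follow the usual finiteness argument of variation of GIT \cite{DH,Tha}. Embed $B$ equivariantly in a projective space. In the cocharacter space of a maximal torus, choose a complete rational fan on each of whose cones the characters of the ambient representation keep a fixed order. For $y\in B$, all cocharacters in the interior of a maximal cone have the same limit. On that closed cone, the weight of any linearized line bundle at $y$ is the linear function given by the character at this limit.

Let $\rho_1,\dots,\rho_l$ generate the rays of the fan. It follows that semistability and stability of $y$, for any line bundle, can be tested on the pairs $(gy,\rho_i)$ with $g\in\GL_r$. The weight of such a pair depends only on the connected component of the fixed locus of $\rho_i$ that contains the limit. Hence the weights of $(\kappa,\lambda,\lambda_k)$ on all these pairs form a finite subset $\Sigma\subset\bb Q^3$. For $(a,b,c)\in\Sigma$, the sign of $a-sb$ changes at most once, at a rational value of $s$. For fixed $s$ and $\varepsilon\ll1$, the sign of $a-sb-\varepsilon c$ is constant, and it equals that of $a-sb$ if the latter is nonzero. This proves the finiteness of the walls, and part (3).

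For an ample line bundle, the set of $y$ whose $\rho_i$-weight is less than a given constant is closed and invariant under the parabolic subgroup of $\rho_i$ \cite[Ch. 2]{MFK}. Its $\GL_r$-saturation is therefore closed. Since $\Sigma$ is finite, $a-sb<0$ is equivalent to $a-sb-\varepsilon c<-\delta$ for $0<\varepsilon\ll\delta\ll1$. So $\mc U(s)$ is open, which completes (1).

By Theorem \ref{T:ample} and the Hilbert--Mumford criterion, $\mc U_\varepsilon(s)$ is the preimage of $[B^{ss}/\GL_r]$ for the ample linearization $\kappa-s\lambda-\varepsilon\lambda_k$. The map $\mc U\to[B/\GL_r]$ is a relative coarse moduli space, so $\mc U_\varepsilon(s)\to B^{ss}/\!/\GL_r$ is a good moduli space, and its target is the stated $\Proj$. For fixed $\varepsilon$, the set $\Sigma$ again gives finitely many walls. The semistable locus at a wall contains those of the two adjacent chambers, and these inclusions induce the wall-crossing morphisms. This proves (2).
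\end{proof}

\section{Destabilizing components and singularities}

We now study which varieties satisfy \eqref{E:HM}. All estimates below are homogeneous in $w$, so we may assume that $w$ comes from a test configuration.

\subsection{Components}

Let $X\in\mc U$ have irreducible components $X_i$, of degrees $d_i:=L^n\cdot X_i$. Given a filtration $w$ of $V$, let $\mu_i$ be the largest of the following numbers: the weights $w(\sigma)$ of the $\sigma\in V$ that do not vanish identically on $X_i$, together with $0$ if $\theta|_{X_i}\ne0$.

\begin{lemma}\label{L:upper}
If $\sigma\in R_j$ does not vanish identically on $X_i$, then $\wt w(\sigma)\le j\mu_i$. Consequently
$$
\kappa(w)\le(n+1)\sum_i\mu_id_i.
$$
\end{lemma}

\begin{proof}
For the divisor $F=X_i\times\{0\}$ on $X_i\times\bb A^1$, the lattice $\Lambda_F$ is $t^{-\mu_i}$ times that of the trivial family. So the first assertion follows from Lemma \ref{L:lattice}. Now filter $R_j$ by the subspaces of sections vanishing on $X_1\cup\dots\cup X_i$. The $i$-th graded piece embeds in $H^0(X_i,L^{[j]})$. Comparing total dimensions, we see that it has dimension $d_ij^n/n!+O(j^{n-1})$. Its induced weights are at most $j\mu_i$, and we sum over $i$.
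\end{proof}

\begin{proof}[Proof of Theorem \ref{T:can}]
Suppose that $\theta$ vanishes on a component of $X$. Choose a family $\mc X\to(C,0)$ as in Lemma \ref{L:smoothing}, with local parameter $t$ at $0$, and let $a:=\max a_i>0$. Let $G\subset X$ be the union of the components with $a_i=a$, and put $e:=L^n\cdot G$. By (Q1), $G$ misses $\Bs$. So $L|_G$ is an ample line bundle generated by the image $V|_G$ of $V$.

Give weight $0$ to the kernel of $V\to V|_G$ and weight $-1$ to the quotient. Then $\mu_i=-1$ on the components of $G$ and $\mu_i\le0$ on the others. By Lemma \ref{L:upper},
$$
\kappa(w)-s\lambda(w)\le-(n+1)e+s\dim V|_G.
$$
It is therefore enough to prove that $\dim V|_G\le(n+1)e$ for all $m$, and that $\dim V|_G\le(n+1)e/2$ for $m=1$.

General elements $\sigma_0,\dots,\sigma_n\in V$ define a finite map $\pi:G\to\bb P^n$ of degree $e$. By Bertini's theorem, each set $\Gamma_l:=\{\sigma_j=0\text{ for all }j\ne l\}\subset G$ consists of $e$ reduced points, which lie in any prescribed dense open subset of $G$. We claim that the restriction map
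\begin{equation}\label{E:inj}
V|_G\to\bigoplus_{l=0}^nV|_{\Gamma_l}
\end{equation}
is injective. Indeed, a general zero-dimensional linear section of an irreducible nondegenerate projective variety spans the linear space that cuts it out. So if $\sigma\in V$ vanishes on $\Gamma_l$, then on each component of $G$ it is a linear combination of the $\sigma_j$ with $j\ne l$. The $\sigma_j$ are linearly independent on each component, since $\pi$ is finite. If $\sigma$ vanishes on all the $\Gamma_l$, it follows that $\sigma|_G=0$. This proves the claim and the first bound.

Assume now that $m=1$. By the choice of $G$, the map $t^{a-1}\theta^{-1}:L\to\omega_{\mc X}(G)$ is regular in codimension one, hence regular, near $\mc X_0$. It is an isomorphism at the generic points of $G$. Composing with the residue map $\omega_{\mc X}(G)=\mc Hom(\mc I_G,\omega_{\mc X})\to\omega_G$, we obtain a generic isomorphism $\iota:L|_G\to\omega_G$. For $\sigma,\sigma'\in V$, the trace of $\iota(\sigma)\sigma'$ under $\pi$ lies in
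$$
H^0\big(\bb P^n,\omega_{\bb P^n}(1)\big)=0.
$$
Evaluating at the point $\pi(\Gamma_l)$, over which $\pi$ is \'etale, we find
$$
\sum_{z\in\Gamma_l}c_z\,\sigma(z)\sigma'(z)=0,
$$
where the constants $c_z$ are nonzero and independent of $\sigma,\sigma'$. So $V|_{\Gamma_l}$ is isotropic for a nondegenerate quadratic form on $\bb C^e$, and it has dimension at most $e/2$. With \eqref{E:inj}, this gives the second bound. Sharpness is shown in Example \ref{E:double}.
\end{proof}

\subsection{Singular points}\label{Sub:points}

Let $X\in\mc U$ be normal, with $L=mK_X$ via $\theta$ and $V\subset H^0(X,L)$. Let $\nu$ range over the non-negative rational multiples of divisorial valuations on $X$, and let $\ld(\nu)$ be the log discrepancy. We claim that
\begin{equation}\label{E:val}
\wt w(\sigma)=\min_\nu\big(\nu(\sigma)+j\,c(\nu)\big)\ \text{ for }\sigma\in R_j,\qquad c(\nu):=\max\Big\{m\ld(\nu),\ \max_{0\ne\tau\in V}\big(w(\tau)-\nu(\tau)\big)\Big\}.
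\end{equation}
Indeed, by \cite[\S4]{BHJ} the $\bb G_m$-invariant divisors $F$ over $X\times\bb A^1$ lying above $t=0$ correspond to such valuations, through $\ord_F(\sum f_it^i)=b\min_i(\nu(f_i)+i)$ with $b=\ord_F(t)$. The log discrepancy of $F$ for the pair $(X\times\bb A^1,X\times\{0\})$ is $b\ld(\nu)$. So a generator of $\Lambda_F$ has order $-b\,c(\nu)$ as a rational section of the pull-back of $L$ from $X$. The components of the central fibre are among these divisors, and \eqref{E:val} follows from Lemma \ref{L:lattice}.

Let $\pi:Y\to X$ be the log canonical modification \cite{OX}, with reduced exceptional divisor $E$. Thus $(Y,E)$ is lc and $K_Y+E$ is $\pi$-ample. Write $m(K_Y+E)=\pi^*L-N$. Then $N\ge0$ is supported over the non-lc locus of $X$, and
\begin{equation}\label{E:ld}
m\ld(\nu)\ge-\nu(N)\quad\text{for all $\nu$, with equality for the components of }N.
\end{equation}
We put
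$$
s_X:=(n+1)\int_0^1\big(d-\vol(\pi^*L-zN)\big)\,dz.
$$
If $m=1$ and $x$ is the only non-lc point, its \emph{local volume} is $\vol(X,x):=-(-N)^n$.

\begin{theorem}\label{T:point}
Let $X$ be as above.
\begin{enumerate}
\item If $X$ is log canonical, then it is $s$-stable for $0<s<d/r$.
\item Assume that $X$ has a unique non-lc point $x$, and that the subspace $V_x\subset V$ of sections vanishing at $x$ is contained in $H^0(\pi^*L-N)$. Then $X$ is not $s$-semistable for $s<s_X$, and it is $s$-stable for $s_X<s<\vol(\pi^*L-N)/r$.
\item If moreover $V_x$ has finite base locus, then $s_X=-(-N)^n$ and $\vol(\pi^*L-N)=d-s_X$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $z\in[0,1]$, let $R_j(z)\subset R_j$ be the space of sections whose divisor on $Y$ is at least $jzN$. Note that in case (2) we have $x\notin\Bs$, by (Q1).

We first prove stability. Let $w\ne0$ be a filtration of $V$, and let $\mu$ be the maximum of $0$ and its largest weight. In case (2), let $u$ be the minimum of $0$ and the largest weight of a section not vanishing at $x$. In case (1), put $u=0$; here $N=0$ and $s_X=0$. In both cases $\lambda(w)\le u+r\mu$.

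We claim that $\wt w\ge(1-z)ju$ on $R_j(z)$. If $\ld(\nu)\ge0$, then $c(\nu)\ge0$. Otherwise $\nu$ is centred at $x$, so that
$$
c(\nu)\ge\max\{m\ld(\nu),u\}\ge zm\ld(\nu)+(1-z)u,
$$
while $\nu(\sigma)\ge-jzm\ld(\nu)$ for $\sigma\in R_j(z)$ by \eqref{E:ld}. The claim follows from \eqref{E:val}. It bounds the second integral in \eqref{E:kappa}.

If $\mu>0$, choose $\tau\in V$ of weight $\mu$. By the claim, $\wt w\ge i\mu$ on $\tau^iR_{j-i}(1)$ for divisible $i$. This bounds the first integral in \eqref{E:kappa}. Together, the two bounds give
$$
\kappa(w)\ge(n+1)\mu\int_0^1(1-z)^n\vol(\pi^*L-N)\,dz+us_X=\mu\vol(\pi^*L-N)+us_X.
$$
Therefore
$$
\kappa(w)-s\lambda(w)\ge\mu\big(\vol(\pi^*L-N)-sr\big)+|u|(s-s_X).
$$
In the stated ranges this is positive unless $\mu=u=0$. In that case $\kappa(w)\ge0$, and $\lambda(w)<0$ because $w\ne0$ has no positive weight. So $X$ is $s$-stable.

To prove instability in (2), give weight $0$ to $V_x$ and weight $-1$ to $V/V_x$, so that $\lambda(w)=-1$. Let $\nu$ be the valuation of a component of $N$, scaled so that $\nu(N)=1$. Then $c(\nu)=-1$, by \eqref{E:ld} and the hypothesis on $V_x$. By \eqref{E:val}, $R_j^{\ge(z-1)j}\subset R_j(z)$. Moreover $\wt w\le0$ by Lemma \ref{L:upper}. Now \eqref{E:kappa} gives $\kappa(w)\le-s_X$, so $\kappa(w)-s\lambda(w)\le s-s_X$.

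In case (3), the divisor $\pi^*L-N$ is $\pi$-ample and no curve outside $\pi^{-1}(x)$ lies in its base locus. So it is nef, and $\vol(\pi^*L-zN)=d+z^n(-N)^n$ for $z\in[0,1]$.
\end{proof}

Theorem \ref{T:wall} is the case $m=1$ of parts (2) and (3).

\begin{example}\label{E:walls}
Let $m=1$ and $n\ge2$. Let $X\subset\bb P^{n+1}$ be a hypersurface of degree at least $n+3$ with a single singular point $x$. Assume that $x$ is semi-quasi-homogeneous of degree $1$ with weights $q_0,\dots,q_n$, and that $a:=1-\sum q_i$ satisfies $0<a\le\min q_i$. The lc modification is the weighted blow-up, and the weight valuation has log discrepancy $-a$ and volume $1/\prod q_i$. So Theorem \ref{T:wall} applies, with
$$
\vol(X,x)=\frac{(1-\sum q_i)^n}{\prod q_i}.
$$
This number is a wall as soon as it is less than $K_X^n/(p_g+1)$. That ratio is at least $1$ for $n=2$, and it tends to $(n+1)!$ as the degree grows.

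The singularities $E_{12},E_{13},E_{14}$ have weights $\frac1{42}(6,14,21)$, $\frac1{30}(4,10,15)$, $\frac1{24}(3,8,12)$, which give the walls $1/42$, $1/20$, $1/12$. In any dimension, take the exponents of $x_0^2+x_1^3+x_2^7+x_3^{43}+\cdots$ from Sylvester's sequence. Then $a=\prod q_i$, and hypersurfaces of large degree have a wall at $s=a^{n-1}<1$. For comparison, when $n=1$ the same formula returns $1$ for the cusp and $2$ for the tacnode, which are the values $\alpha=9/11$ and $\alpha=7/10$.
\end{example}

\subsection{The first chamber and the last wall}

Both ends of the program are controlled by the constant filtrations $w=\pm1$. By Lemma \ref{L:upper}, we have $\kappa(-1)\le0$ and $\kappa(1)\le(n+1)d$.

\begin{lemma}\label{L:ends}
If $\kappa(-1)=0$, then $v=0$ on the central fibre of the test configuration of $w=-1$. If $\kappa(1)=(n+1)d$, then $\theta=0$ on the central fibre of the test configuration of $w=1$.
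\end{lemma}

\begin{proof}
Put $\mu=0$ in the first case and $\mu=1$ in the second. All weights on $H^0(\mc X_0,L^{[j]})$ are at most $j\mu$. Suppose that an eigensection $\sigma$ has smaller weight. As $\mc X_0$ is reduced, $\sigma$ is nonzero on some component. Then $\sigma^iH^0(\mc X_0,L^{[ij]})$ fills a fraction of $H^0(\mc X_0,L^{[2ij]})$ that is bounded away from zero, and its weights fall short of $2ij\mu$ by at least a fixed multiple of $i$. This contradicts $\kappa(w)=(n+1)\mu d$.

So $\bb G_m$ acts trivially on $\mc X_0$, and with weight $\mu$ on $L|_{\mc X_0}$. The maps $v$ and $\theta$ are equivariant, and their sources have weights $w$ and $0$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(4)]
For $0<s<d/r$, the dense open substack $\mc M\subset\mc U$ consists of $s$-stable points by Theorem \ref{T:point}(1). They are GIT stable for $\varepsilon\ll1$, so the coarse space of $\mc M$ is a dense open subset of the quotient.

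Let $0<s\ll1$ and $X\in\mc U(s)$. As there are finitely many walls, $X$ is $0$-semistable, so $\kappa(-1)=0$. By Lemma \ref{L:ends}, the base locus of the corresponding test configuration contains the whole central fibre. By (Q1), $X$ is slc and $L=\omega_X^{[m]}$. Moreover $V\to H^0(X,L)$ is injective. Otherwise, giving weight $1$ to its kernel and $0$ to the quotient, we would get $\kappa(w)\le0<\lambda(w)$ from Lemma \ref{L:upper}.

By Lemma \ref{L:stack}, we obtain open inclusions $\ov{\mc M}(s)\subset\mc U(s)\subset\ov{\mc M}$. The first stack is nonempty, and it is universally closed because its good moduli space is proper. The last one is separated and irreducible. So the three coincide.
\end{proof}

\begin{proposition}\label{P:last}
Put $s_{\max}:=(n+1)d/r$. Then $\mc U(s)$ is empty for $s>s_{\max}$. A point $X\in\mc U$ is $s_{\max}$-semistable if and only if $\Bs=\emptyset$ and the image cycle of $X$ in $\bb P(V)$ is Chow semistable.
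\end{proposition}

\begin{proof}
The first assertion follows from $\kappa(1)\le(n+1)d$ and $\lambda(1)=r$.

Suppose that $\Bs=\emptyset$ on $X$. On a modification of the compactified test configuration of $w$, write $L=M+Z$, where $M$ is the pull-back of $\mc O_{\bb P(V)}(1)$ and $Z\ge0$ lies in the central fibre. As $L$ and $M$ are relatively nef,
$$
\kappa(w)-M^{n+1}=\sum_{i=0}^nZ\cdot L^i\cdot M^{n-i}\ge0,
$$
with equality if the central fibre has no base points. The image cycle is Chow semistable if and only if $M^{n+1}-s_{\max}\lambda(w)\ge0$ for all $w$ \cite{Mum}, and this quantity does not change when a constant is added to $w$. So Chow semistability implies $s_{\max}$-semistability.

Conversely, let $X$ be $s_{\max}$-semistable. By Lemma \ref{L:ends}, its limit $X'$ under $w=1$ has $\theta=0$. So $X'$, and hence $X$, has no base points. For any $w$ and $c\gg0$, the limit of $X$ in the projective variety $B$ under $w+c$ is the limit of $X'$ under $w$. It has $\theta=0$ as well, and therefore no base points. Thus $\kappa(w+c)=M^{n+1}$ for this test configuration, and the cycle is Chow semistable.
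\end{proof}

\begin{example}\label{E:double}
Let $m=1$, and let $\mc M$ be a component containing the double covers of $\bb P^n$ branched along a smooth hypersurface of degree $2n+4$. Then $d=2$, $r=n+1$ and $s_{\max}=2$. Scaling $\theta$ to zero, we see that each such cover, taken with $\theta=0$, is a point of $\mc U$. Its image cycle $2[\bb P^n]$ is Chow semistable, so it is $2$-semistable by Proposition \ref{P:last}. It is not canonically polarized, which shows that Theorem \ref{T:can} is sharp for every $n$. Moreover, a general pencil of branch divisors gives, after a double cover of the base, a complete curve in $\mc B$ along which $\theta=0$ and $L$ is pulled back from $\bb P^n$. The degree of $\kappa$ on this curve is zero, so $\kappa$ is not ample on $B$.
\end{example}

\end{document}
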